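\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand\mo{\mathcal O}
\newcommand\ml{\mathcal L}
\newcommand\mn{\mathcal N}
\newcommand\lra{\longrightarrow}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\BB{\mathbb B}
\newcommand\nn{\mathbf n}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Calabi--Yau manifolds with prescribed moduli]
{Logarithmic deformations and Calabi--Yau manifolds with prescribed moduli}
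\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

This paper gives a method for constructing Calabi--Yau manifolds whose
moduli space is prescribed in advance. By a \emph{Calabi--Yau manifold} we mean
a simply connected complex projective manifold $X$ with trivial canonical
bundle and $H^{q}\mo_{X}=0$ for $0<q<\dim X$. By a \emph{Calabi--Yau moduli
space} we mean a whole connected component of the coarse moduli space of
polarized Calabi--Yau manifolds. In particular, we never restrict to the
deformations which preserve an automorphism or a singularity.

Our starting point is the work of Cynk and van Straten \cite{CvS}. They
split the deformations of a resolved double cover into two parts. The first
consists of the \emph{logarithmic} deformations of the base together with the
branch divisor, and can be read off from the geometry of that divisor. The
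second consists of the \emph{transverse} deformations. One would like to
reverse this procedure: to choose a variety with a divisor, and to find a
Calabi--Yau manifold which has the logarithmic deformations of this pair and no
others. There are two obstacles. The transverse deformations have to be
removed. Moreover, a Galois cover with trivial canonical bundle requires the
branch divisor to be anticanonical with weights $1-\frac1n\geq\frac12$, and this
excludes all divisors of large degree.

Let $B$ be a rationally connected projective manifold, let $D=\sum D_{j}$ be
a divisor with simple normal crossings, and suppose that
\[K_{B}+\sum\alpha_{j}D_{j}\sim_{\QQ}0,\qquad
\alpha_{j}\in\left\{\tfrac1{n_{j}},\;1-\tfrac1{n_{j}}\right\}.\]
We impose a combinatorial condition on the integers $n_{j}$
(Definition~\ref{def:adm}). It holds, for instance, if they take at most two
values or are totally ordered by divisibility. The main result
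(Theorems~\ref{thm:main} and \ref{thm:fam}) is that \emph{there is a Calabi--Yau
manifold $X$, fibred over $B$, whose deformations are exactly the logarithmic
deformations of $(B,D)$}. The result is global: for a suitable polarization,
two members of the resulting family are isomorphic if and only if the
corresponding polarized pairs are. The Weil--Petersson metric is given by an
integral over $B$.

We draw three consequences.
\begin{itemize}
\item[(1)] \emph{A Calabi--Yau moduli space can be a non--arithmetic ball
quotient} (Theorem~\ref{thm:ball}). As Weil--Petersson completions we obtain the
quotients by the Hecke groups $(2,n,\infty)$ for all even $n\geq8$, a compact
and a non--compact non--arithmetic surface, and the non--arithmetic threefold
of Deligne and Mostow.
\item[(2)] For \emph{every} lattice polytope, reflexive or not, the moduli
space of non--degenerate Laurent polynomials with this Newton polytope is a
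dense open subset of a Calabi--Yau moduli space (Example~\ref{ex:toric}). The
same is true of the moduli space of hyperelliptic curves of any genus.
\item[(3)] There are Calabi--Yau moduli spaces of general type of every
positive dimension, and those of dimension one have unbounded genus
(Theorem~\ref{thm:gt}).
\end{itemize}

The closest earlier work concerns cyclic covers. Complete families of
Calabi--Yau manifolds over Shimura varieties were constructed by Borcea
\cite{Bor}, Voisin \cite{Voi} and Rohde \cite{Roh}, see also \cite{GvG}. Sheng,
Xu and Zuo \cite{SXZ} resolved cyclic covers branched along a reduced normal
crossing divisor, and obtained complete families parametrized by an even number
of ordered points on a line. Yu and Zheng \cite{YZ} classified the families of
ball type among the triple covers of $(\PP^{1})^{n}$, decided which are complete,
and proved that their monodromy groups are arithmetic. As far as we know, every
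lattice previously known to uniformize a Calabi--Yau moduli space is
arithmetic. Pairs with weights $1-\frac1n$ and unimodular triangulations were
used in \cite{ETW,Sin} to produce Calabi--Yau varieties of large index. That
logarithmic deformations of weighted anticanonical pairs are unobstructed is
due to Katzarkov, Kontsevich and Pantev \cite{KKP}; we shall not use it.

The construction has two steps. In Section~\ref{sec:el} we trade each divisor of
weight $\frac1n$ for $n$ divisors of weight $1-\frac1n$ in a projective bundle,
without changing the deformations. This is a geometric form of Dirichlet's beta
integral. In Sections~\ref{sec:res} and \ref{sec:tr} we multiply by two rigid
hyperplane arrangements, take a cyclic cover and resolve it. Multiplication by
a rigid factor goes back to van Geemen's half twist \cite{vG} and appears in
\cite{CH,Roh,YZ}. We show that two suitable factors destroy all transverse
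deformations, including those created by the resolution. The price is a large
dimension, and we make no claim about Calabi--Yau threefolds.

\section{Logarithmic deformations}
\label{sec:log}

Throughout, a \emph{pair} $(B,\Delta)$ consists of a rationally connected complex
projective manifold $B$ and a $\QQ$--divisor $\Delta=\sum\alpha_{j}D_{j}$ with
$0<\alpha_{j}<1$ and $K_{B}+\Delta\sim_{\QQ}0$. The $D_{j}$ are smooth but may be
disconnected, and $D=\sum D_{j}$ is reduced with simple normal crossings. Recall
that $B$ is simply connected and $H^{q}\mo_{B}=0$ for $q>0$, so $\Pic B$ is
torsion free. If $m\Delta$ is integral, there is therefore a rational
$m$--canonical form with divisor $-m\Delta$, unique up to a constant. Its $m$--th
root $\omega$ is the (multivalued) \emph{volume form} of the pair. The measure
$|\omega|^{2}$ is single valued, and it has finite mass because $\alpha_{j}<1$.

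Let $\Theta_{B}(\log D)$ be the sheaf of vector fields tangent to all $D_{j}$. The
simultaneous deformations of $B$ and the $D_{j}$ have tangent space
$H^{1}\Theta_{B}(\log D)$ and obstructions in $H^{2}\Theta_{B}(\log D)$, see
\cite{Kaw}. If $C+D$ has simple normal crossings, there is an exact sequence
\begin{equation}\label{eq:log}
0\lra\Theta_{B}(\log(C+D))\lra\Theta_{B}(\log C)\lra\bigoplus_{j}\mn_{D_{j}|B}\lra0 .
\end{equation}

For $n\geq3$ put
\[P_{n}=\{x_{0}+\dots+x_{n-1}=0\}\subset\PP^{n-1},\qquad
H_{n}=\{x_{0}\cdots x_{n-1}=0\}\subset P_{n}.\]
Thus $H_{n}$ is a union of $n$ general hyperplanes in $P_{n}\cong\PP^{n-2}$, and
$(P_{n},(1-\frac1n)H_{n})$ is a pair. A product of pairs is a pair in the obvious
way, and we use the same symbol for a divisor on a factor and for its pull--back.

\begin{lemma}\label{lem:prod}
The map $v\mapsto(v,0)$ induces isomorphisms
\[H^{q}\Theta_{B}(\log D)\cong H^{q}\Theta_{B\times P_{n}}(\log(D+H_{n}))
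\quad\text{for all }q.\]
\end{lemma}
\begin{proof}
By the K\"unneth formula it is enough to see that $\Theta_{P_{n}}(\log H_{n})$ has
no cohomology. In \eqref{eq:log}, taken with $C=0$, the second and the third
sheaf have no higher cohomology, and each has an $n(n-2)$--dimensional space of
sections. The map between these spaces is injective, as only the identity
preserves each of $n$ general hyperplanes in $\PP^{n-2}$.
\end{proof}

To positive integers $n_{1},\dots,n_{r}$ we attach the simplex
\[\Sigma(n_{1},\dots,n_{r})=\{v\in\RR_{\geq0}^{r}:h(v)=1\},\qquad
h(v)=\sum_{j}\frac{v_{j}}{n_{j}}.\]
It is a lattice polytope for the affine lattice $\ZZ^{r}\cap\{h=1\}$. A
triangulation of a lattice polytope is \emph{unimodular} if the vertices of each
maximal simplex form an affine basis of the lattice. It is \emph{regular} if the
maximal simplices are the domains of linearity of a convex function.

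\begin{definition}\label{def:adm}
A finite set $\nn$ of integers $\geq2$ is \emph{good} if its largest element $N$
is at least $4$ and is divisible by all the others, and $\Sigma(\nn)$ has a regular
unimodular triangulation. A pair is \emph{admissible} if
$\alpha_{j}\in\{\frac1{n_{j}},1-\frac1{n_{j}}\}$ with all $n_{j}$ in one good set. We call
$n_{j}$ the \emph{level} of $D_{j}$. The divisor $D_{j}$ is \emph{light} if
$\alpha_{j}<\frac12$ and \emph{heavy} otherwise.
\end{definition}

\begin{lemma}\label{lem:good}
Let $\nn$ be a finite set of integers $\geq2$, all dividing its largest element
$N\geq4$.
\begin{itemize}
\item[(a)] If $\nn$ has at most three elements, then it is good.
\item[(b)] If $\nn$ is good, then so is $\nn\cup\{mN\}$ for every $m\geq1$.
\item[(c)] The set $c\,\nn$ is good for some $c\geq1$.
\item[(d)] If $\nn$ is good and $n_{1},\dots,n_{r}\in\nn$, repetitions being
allowed, then $\Sigma(n_{1},\dots,n_{r})$ has a regular unimodular triangulation.
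\end{itemize}
\end{lemma}
\begin{proof}
Any regular subdivision into lattice polytopes can be refined, by pulling the
lattice points one after another, to a regular triangulation in which all
lattice points are vertices. In dimension at most two such a triangulation is
unimodular, which gives (a). Part (c) is the theorem of Knudsen, Mumford and
Waterman \cite[Ch.~III]{KKMS}, by which some dilation of any lattice polytope has a
regular unimodular triangulation.

For (b) and (d) we recall the chimney lemma (see \cite{HPPS}). Let $Q$ have a
regular unimodular triangulation, and let $\ell\not\equiv0$ be an integral affine
function which is non--negative on $Q$. Then
\[Q_{\ell}=\{(v,y):v\in Q,\ 0\leq y\leq\ell(v)\}\]
has such a triangulation too. Indeed, the parts of $Q_{\ell}$ over the simplices
of $Q$ form a regular subdivision, which we refine as above. The vertices of a
maximal simplex then project onto the vertices of a unimodular simplex of $Q$.
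Exactly two of them have the same image, and these are at distance one. So the
simplex is unimodular.

Now take $Q=\Sigma(n_{1},\dots,n_{r})$ and $\ell=v_{r}$. The map
\[(v,y)\longmapsto(v_{1},\dots,v_{r-1},v_{r}-y,my)\]
sends $Q_{\ell}$ onto $\Sigma(n_{1},\dots,n_{r},mn_{r})$. It identifies the affine
lattices if $m=1$. It also does so if all $n_{j}$ divide $n_{r}$, since then the
last coordinate of every lattice point of the target is divisible by $m$. The
second case gives (b). The first gives (d), because a subset of $\nn$
corresponds to a face of $\Sigma(\nn)$.
\end{proof}

\section{Elementary transformations}
\label{sec:el}

Let $(B,\Delta)$ be a pair in which $D_{1}$ has weight $\frac1n$, $n\geq3$, and let
$s\in H^{0}\mo_{B}(D_{1})$ be an equation of $D_{1}$. In the bundle of lines of
$\mo_{B}(-D_{1})\oplus\mo_{B}^{\,n-1}$, with coordinates $(u:x_{1}:\dots:x_{n-1})$,
consider
\[B'=\{su+x_{1}+\dots+x_{n-1}=0\}.\]
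This is a $\PP^{n-2}$--bundle over $B$. Put
\[\Delta'=\sum_{j\neq1}\alpha_{j}D_{j}+\left(1-\tfrac1n\right)\{ux_{1}\cdots x_{n-1}=0\}\]
and let $D'$ be the support of $\Delta'$. The preimage of $D_{1}$ is not a part
of $D'$. The substitution $x_{0}=su$ defines a birational map
$B'\dashrightarrow B\times P_{n}$, which is an isomorphism over $B\setminus D_{1}$.

\begin{prop}\label{prop:el}
$(B',\Delta')$ is a pair, and its volume form is that of $B\times P_{n}$. For a
local section $v$ of $\Theta_{B}(\log D)$, the vector field $(v,0)$ on
$B\times P_{n}$ is a section of $\Theta_{B'}(\log D')$. The induced maps
\[H^{q}\Theta_{B}(\log D)\lra H^{q}\Theta_{B'}(\log D')\]
are isomorphisms for all $q$.
\end{prop}
\begin{proof}
We first check that $D'$ has simple normal crossings at a point over $D_{1}$. If
$u\neq0$ there, we set $u=1$ and eliminate $s$. Then $x_{1},\dots,x_{n-1}$ and the
remaining coordinates of $B$ are local coordinates on $B'$. If $u=0$, at least
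two of the $x_{i}$ are non--zero. We set one of them equal to $1$ and eliminate
another. In both cases the branches of $D'$ are coordinate hyperplanes.

Let $\widehat B$ be the closure of the graph of the birational map, with
projections $\sigma$ to $B'$ and $\tau$ to $B\times P_{n}$. The base ideal of the
map is $(x_{1},\dots,x_{n-1})$. The inverse map is $(x_{0}:sx_{1}:\dots:sx_{n-1})$, and
its base ideal is $(x_{0},s)$. Hence $\sigma$ is the blow--up of the stratum
\begin{equation}\label{eq:Z}
Z=\{x_{1}=\dots=x_{n-1}=0\}\cong D_{1}
\end{equation}
of $D'$, and its exceptional divisor is the strict transform of $D_{1}\times P_{n}$.
Similarly, $\tau$ is the blow--up of the stratum $D_{1}\times\{x_{0}=0\}$ of
$D+H_{n}$. Its exceptional divisor $G$ is the strict transform of
$\{s=0\}\subset B'$.

The volume form of $B\times P_{n}$ has order $1-\frac1n-(1-\frac1n)=0$ along $G$.
So its divisor on $B'$ is $-\Delta'$, which proves the first assertion. For the
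second, note that in a local trivialization of $\mo_{B}(D_{1})$ the field $(v,0)$
becomes
\begin{equation}\label{eq:lift}
v-\frac{v(s)}{s}\,u\frac{\partial}{\partial u},
\end{equation}
and $v(s)/s$ is regular.

Under the blow--up of a stratum, the logarithmic tangent bundle pulls back to
the logarithmic tangent bundle of the reduced total transform. The two total
transforms on $\widehat B$ differ by $G$, so \eqref{eq:log} gives
\[0\lra\sigma^{*}\Theta_{B'}(\log D')\lra\tau^{*}\Theta_{B\times P_{n}}(\log(D+H_{n}))
\lra\mn_{G|\widehat B}\lra0 .\]
The last sheaf has degree $-1$ on the fibres of the $\PP^{1}$--bundle $G$, and
therefore has no cohomology. Pull--back by $\sigma$ or $\tau$ preserves the
cohomology of vector bundles, so the last assertion follows from
Lemma~\ref{lem:prod}.
\end{proof}

The pair $(B',\Delta')$ has the same levels as $(B,\Delta)$ and one light divisor
less.

\section{Resolution of a cyclic cover}
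\label{sec:res}

Let $(B,\Delta)$ be admissible, with levels in a good set whose largest element is
$N$. Applying Proposition~\ref{prop:el} to the light divisors in turn, we reach
a pair on a variety $Y_{0}$ with only heavy divisors. Put
\[Y=Y_{0}\times P_{N}\times P_{N},\qquad
d=\dim Y=\dim B+\sum_{D_{j}\text{ light}}(n_{j}-2)+2(N-2).\]
Let $R=R_{1}+\dots+R_{r}$ be the boundary of the product pair. From now on
$n_{j}$ denotes the level of $R_{j}$, so that
\begin{equation}\label{eq:rel}
N(K_{Y}+R)\sim\sum_{j}\frac N{n_{j}}R_{j}.
\end{equation}
We shall resolve the cyclic cover defined by this relation by pulling back a
toric model.

Let $\Lambda=\{v\in\ZZ^{r}:h(v)\in\ZZ\}$. It has index $N$ in $\ZZ^{r}$, and its
dual is $\Lambda^{*}=\ZZ^{r}+\ZZ h$, where $h=(\frac1{n_{1}},\dots,\frac1{n_{r}})$. Fix a
regular unimodular triangulation of $\Sigma=\Sigma(n_{1},\dots,n_{r})$, which exists
by Lemma~\ref{lem:good}(d). The cones over its simplices define a smooth toric
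variety $V$ with torus $T=\Lambda\otimes\CC^{*}$, together with a projective
morphism $V\to\CC^{r}$ of degree $N$. The invariant prime divisors $V_{a}$ of $V$
correspond to the lattice points $a\in\Sigma$, and the character $\chi^{h}$ has
divisor $\sum V_{a}$.

By \eqref{eq:rel} there is a homomorphism $w\mapsto\ml(w)$ from $\Lambda^{*}$ to
$\Pic Y$ with
\[\ml(e_{j})=\mo_{Y}(R_{j}),\qquad\ml(h)=\mo_{Y}(K_{Y}+R).\]
Let $\mathcal T\to Y$ be the corresponding $T$--torsor, so that sections of
$\ml(w)$ are functions of weight $w$ on $\mathcal T$. The equations of the $R_{j}$
define an equivariant morphism $\mathcal T\to\CC^{r}$, which is smooth because $R$
has simple normal crossings. We define
\[X=(\mathcal T\times_{\CC^{r}}V)/T,\qquad\rho:X\lra Y.\]
Over an open subset $U\subset Y$ on which $\mathcal T$ is trivial, this is simply
$U\times_{\CC^{r}}V$. Rescaling the equations of the $R_{j}$ does not change $X$, as
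$T\to(\CC^{*})^{r}$ is onto. Let $E_{a}\subset X$ be the divisor induced by $V_{a}$; it
may be empty or disconnected. Put $E=\sum E_{a}$.

For $0\leq i<N$ let $w_{i}\in\Lambda^{*}$ be the vector of fractional parts of $ih$,
and put $\ml_{i}=\ml(w_{i})$. For a lattice point $a\in\Sigma$ let
$I(a)=\{j:a_{j}>0\}$ and $R_{a}=\bigcap_{j\in I(a)}R_{j}$.

\begin{prop}\label{prop:res}
The variety $X$ is smooth and projective, $E$ has simple normal crossings, and
$\rho(E_{a})=R_{a}$. Moreover
\begin{itemize}
\item[(a)] $\Theta_{X}(\log E)=\rho^{*}\Theta_{Y}(\log R)$ and $K_{X}\sim0$,
\item[(b)] the higher direct images of $\mo_{X}$ and $\mo_{E_{a}}$ vanish, and
\[\rho_{*}\mo_{X}=\bigoplus_{i=0}^{N-1}\ml_{i}^{-1},\qquad
\rho_{*}\mo_{E_{a}}=\bigoplus_{\substack{0\leq i<N\\ n_{j}|i\text{ for all }j\in I(a)}}
\ml_{i}^{-1}|_{R_{a}}.\]
\end{itemize}
\end{prop}
\begin{proof}
After pull--back to $\mathcal T$, the map $\rho$ is a smooth base change of
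$V\to\CC^{r}$. This gives the first sentence; a relatively ample invariant divisor
on $V$ induces a $\rho$--ample combination of the $E_{a}$. The forms $dx_{j}/x_{j}$
are a basis of the logarithmic forms both on $\CC^{r}$ and on $V$, which gives
the first equality in (a). Taking determinants we get $K_{X}+E\sim\rho^{*}(K_{Y}+R)$.
But $\chi^{h}$ is a section of $\rho^{*}\ml(h)$ with divisor $E$, so $K_{X}\sim0$.

The fans of $V$ and $V_{a}$ have convex support, so their structure sheaves have
no higher cohomology (Demazure vanishing, \cite[\S9.2]{CLS}). The functions on
$V$ are spanned by the $\chi^{w}$ with $w\in\Lambda^{*}$, $w\geq0$. They form a free
$\CC[x_{1},\dots,x_{r}]$--module with basis $\chi^{w_{i}}$. The functions on $V_{a}$ are
spanned by those $\chi^{w}$ for which moreover $w$ has zero entries on $I(a)$.
They form a free module over $\CC[x_{j}:j\notin I(a)]$, with basis the $\chi^{w_{i}}$
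which have this property. Now (b) follows by flat base change and taking
$T$--invariants.
\end{proof}

Each factor $P_{N}$ contains $N$ hyperplanes of level $N$. Hence
\begin{equation}\label{eq:Li}
\ml_{i}=\mathcal M_{i}\boxtimes\mo(i)\boxtimes\mo(i)
\end{equation}
for some line bundle $\mathcal M_{i}$ on $Y_{0}$. On $P_{N}\cong\PP^{N-2}$ the sheaf
$\mo(-i)$ has no cohomology for $1\leq i\leq N-2$. For $i=N-1$ it has cohomology
only in degree $N-2\geq2$.

\begin{prop}\label{prop:cy}
$X$ is a Calabi--Yau manifold, and the natural map $f:X\to B$ satisfies
$f_{*}\mo_{X}=\mo_{B}$.
\end{prop}
\begin{proof}
By \eqref{eq:Li} the sheaves $\ml_{i}^{-1}$ with $i\neq0$ have zero direct image on
$B$, so $f_{*}\mo_{X}=\mo_{B}$. For $1\leq i\leq N-2$ they have no cohomology. Since
$w_{N-1}=\sum e_{j}-h$, we have $\ml_{N-1}^{-1}=\mo_{Y}(K_{Y})$. As $Y$ is rationally
connected, it follows that $H^{q}\mo_{X}=0$ for $0<q<d$.

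It remains to prove that $X$ is simply connected. The group
$\pi=\pi_{1}(Y\setminus R)$ is generated by the meridians of $R$. The map
$X\setminus E\to Y\setminus R$ is the covering defined by the kernel $\pi'$ of the
homomorphism $\pi\to\QQ/\ZZ$ which sends a meridian of $R_{j}$ to $1/n_{j}$. Number
the divisors so that $R_{1}$ comes from a hyperplane in the last factor $P_{N}$,
and let $\gamma$ be its meridian. It is central in $\pi$, because the complement
of a general arrangement in a projective space of dimension at least two has
abelian fundamental group (Zariski). Therefore $\pi'$ is generated by $\gamma^{N}$
and the elements $g\gamma^{-N/n_{j}}$, where $g$ runs over the meridians of the
$R_{j}$, $j\neq1$.

Since $\pi=\pi'\langle\gamma\rangle$, elements of $\pi'$ which are conjugate in $\pi$
are conjugate in $\pi'$. Every component of $R_{j}$ meets $R_{1}$, so we may take
$g$ and $\gamma$ to be the standard loops near a general point of that
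intersection. Then $\gamma^{N}$ and $g\gamma^{-N/n_{j}}$ come from the local
fundamental group $\Lambda\cap(\ZZ e_{1}+\ZZ e_{j})$ of the covering. This lattice is
generated by the lattice points $a$ on the corresponding edge of $\Sigma$, and $a$
represents a meridian of $E_{a}$. Thus the surjection $\pi'\to\pi_{1}(X)$ is trivial.
\end{proof}

\section{Vanishing of transverse deformations}
\label{sec:tr}

By construction $Y$ is birational over $B$ to $B\times F$, where $F$ is a product of
spaces $P_{n}$. A local section $v$ of $\Theta_{B}(\log D)$ gives the vector field
$(v,0)$ on $B\times F$. By Propositions~\ref{prop:el} and \ref{prop:res}(a) it
lifts to a regular vector field on $X$. We obtain an injective homomorphism of
sheaves of Lie algebras
\[\lambda:\Theta_{B}(\log D)\lra f_{*}\Theta_{X}.\]
Further deformations of $X$ could come from the non--trivial eigenspaces of the
cover, or from the normal bundles of the $E_{a}$. For a smooth double cover these
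two sources make up the transverse deformations of \cite{CvS}. Here both vanish.

\begin{lemma}\label{lem:van}
For $q=0,1$ we have
\begin{itemize}
\item[(a)] $H^{q}(\Theta_{Y}(\log R)\otimes\ml_{i}^{-1})=0$ for $1\leq i\leq N-1$,
\item[(b)] $H^{q}\mn_{E_{a}|X}=0$ for all $a$.
\end{itemize}
\end{lemma}
\begin{proof}
The bundle $\Theta_{Y}(\log R)$ is a sum of three bundles, each pulled back from
one factor of $Y$. After twisting by $\ml_{i}^{-1}$, each summand is an exterior
tensor product in which at least one factor is $\mo_{P_{N}}(-i)$. This factor has
no cohomology in degrees $0$ and $1$, which proves (a).

As $K_{X}\sim0$, the normal bundle of $E_{a}$ is its canonical bundle. By Serre
duality we have to show that $H^{p}\mo_{E_{a}}=0$ for $p\geq d-2$. Consider a summand
$\ml_{i}^{-1}|_{R_{a}}$ in Proposition~\ref{prop:res}(b). If $i\neq0$, then no
$j\in I(a)$ has level $N$, so $R_{a}$ is the product of a subvariety of $Y_{0}$ with
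$P_{N}\times P_{N}$. Also $i\neq N-1$, since $i$ and $N$ have a common factor $n_{j}$.
By \eqref{eq:Li} this summand has no cohomology. Hence
$H^{p}\mo_{E_{a}}=H^{p}\mo_{R_{a}}$. Finally, $R_{a}$ is always the product of a subvariety
of $Y_{0}$ with two linear spaces. So this group vanishes for $p>\dim Y_{0}$, and
$\dim Y_{0}\leq d-4$.
\end{proof}

\begin{theorem}\label{thm:main}
For every admissible pair $(B,\Delta)$ there is a Calabi--Yau manifold $X$ with a
morphism $f:X\to B$ with connected fibres such that
\[H^{1}\Theta_{X}\cong H^{1}\Theta_{B}(\log D).\]
This isomorphism is induced by $\lambda$, and it is the tangent map of an
isomorphism between the formal deformation spaces of $(B,D)$ and of $X$.
\end{theorem}
\begin{proof}
The map induced by $\lambda$ is the composition
\[H^{q}\Theta_{B}(\log D)\lra H^{q}\Theta_{Y}(\log R)\lra H^{q}\Theta_{X}(\log E)
\lra H^{q}\Theta_{X}.\]
The first arrow is bijective by Proposition~\ref{prop:el} and
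Lemma~\ref{lem:prod}. By Proposition~\ref{prop:res} the second is the inclusion
of the summand $i=0$ in $\bigoplus_{i}H^{q}(\Theta_{Y}(\log R)\otimes\ml_{i}^{-1})$. It is
bijective for $q=1$ by Lemma~\ref{lem:van}(a). By \eqref{eq:log} and
Lemma~\ref{lem:van}(b) the third is bijective for $q=1$ and injective for $q=2$.

A deformation of $(B,D)$ over a local Artin algebra is glued from trivial
deformations of affine open sets $U_{\mu}$, by exponentials of logarithmic vector
fields with coefficients in the maximal ideal. Applying $\lambda$ to these fields
we glue the $f^{-1}(U_{\mu})$ to a deformation of $X$. This is a morphism of
deformation functors which is bijective on tangent spaces and injective on
obstruction spaces. Hence it is an isomorphism on hulls.
\end{proof}

In particular $H^{0}\Theta_{B}(\log D)\subset H^{0}\Theta_{X}=0$, and the deformations of
$(B,D)$ are unobstructed, because those of $X$ are \cite{Tian,Tod}.

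\begin{example}
Let $\tilde Y\to\PP^{3}$ be a sequence of blow--ups which resolves a double octic
crepantly, with smooth branch divisor $D^{*}$, as in \cite[\S6]{CvS}. The pair
$(\tilde Y,\frac12D^{*})$ is admissible, with the good set $\{2,4\}$. We get a
Calabi--Yau sevenfold whose deformations are precisely the equisingular
deformations of the octic, whatever the genera of the blown--up curves.
\end{example}

\section{Moduli spaces}
\label{sec:mod}

Polarized Calabi--Yau manifolds with a given Hilbert polynomial have a
quasi--projective coarse moduli space \cite{Vie}. In dimension at least three it
is locally the quotient of the smooth Kuranishi space by a finite group. Its
connected components are therefore normal and irreducible. For a family with
holomorphically varying volume forms $\Omega_{t}$, the Weil--Petersson form has the
potential $-\log\int|\Omega_{t}|^{2}$, see \cite{Tian,Tod}.

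By a \emph{family of admissible pairs} we mean a smooth projective morphism
$\mathcal B\to S$ to a smooth irreducible variety, with divisors $\mathcal D_{j}$ having
relative simple normal crossings, fixed weights $\alpha_{j}$ making the fibres
admissible, and a relatively ample line bundle $A$. Two fibres are
\emph{isomorphic} if there is an isomorphism which respects $A$ and each $D_{j}$.
The family is \emph{complete} if its Kodaira--Spencer map to
$H^{1}\Theta_{B_{t}}(\log D_{t})$ is onto for all $t$.

\begin{theorem}\label{thm:fam}
Consider a family of admissible pairs. If $\Pic S\neq0$, replace $S$ by a
sufficiently small Zariski neighbourhood of any given point. Then the manifolds
$X_{t}$ form a smooth projective family over $S$, with a relatively ample line
bundle $L$, such that
\begin{itemize}
\item[(a)] $\lambda$ identifies the Kodaira--Spencer maps of the two families,
\item[(b)] $(X_{t},L_{t})\cong(X_{t'},L_{t'})$ if and only if the pairs over $t$ and $t'$
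are isomorphic,
\item[(c)] the Weil--Petersson form has the potential
$-\log\int_{B_{t}}|\omega_{t}|^{2}$.
\end{itemize}
\end{theorem}
\begin{proof}
The constructions of Sections~\ref{sec:el} and \ref{sec:res} can be carried out over
$S$, with one fixed triangulation. We only need \eqref{eq:rel} for the relative
canonical class. It holds up to a line bundle from $S$, which we have made
trivial. Formula \eqref{eq:lift} and Proposition~\ref{prop:res}(a) also lift
logarithmic vector fields on the total space $\mathcal B$. Applying this to local
lifts of a vector field on $S$ gives (a).

The volume form of $X_{t}$ is the pull--back of $\omega_{t}\wedge\omega_{F}$ by a rational
map $X_{t}\dashrightarrow B_{t}\times F$ of degree $N$, and the volume form $\omega_{F}$ of
$F$ does not depend on $t$. So (c) follows from Fubini's theorem.

For (b) we must choose $L$ with care. Let $\Pi$ be the lattice $H^{2}(X_{t},\ZZ)=\Pic X_{t}$ of one
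fibre, and let $\Aut\Pi$ be the group preserving its intersection form of degree
$d$. Let $\Pi_{0}\subset\Pi$ be spanned by $f^{*}A$, the tautological bundles of the
tower of projective bundles $Y\to B$, and the $E_{a}$. These classes are defined on
the whole family, so monodromy fixes them, and some combination $L_{0}$ of them
is relatively ample. For an ample real class $L$ the quadratic form
\[x\longmapsto2(x\cdot L^{d-1})^{2}-L^{d}\,(x^{2}\cdot L^{d-2})\]
is positive definite by the Hodge index theorem. It depends continuously on $L$
and is preserved by the stabilizer of $L$. Hence only finitely many elements of
$\Aut\Pi$ have a fixed point in a small compact neighbourhood of $L_{0}$. Choose a
relatively ample class in $\Pi_{0}\otimes\QQ$ in this neighbourhood, avoiding the
fixed spaces of those of them which do not fix $\Pi_{0}$ pointwise. A multiple $L$
of this class has the property that its stabilizer fixes $\Pi_{0}$ pointwise.

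Let $\varphi:(X_{t},L_{t})\to(X_{t'},L_{t'})$ be an isomorphism. Composing $\varphi^{*}$ with
parallel transport, we see that $\varphi$ respects all classes in $\Pi_{0}$. Since
$f_{*}\mo_{X}=\mo_{B}$, the section rings of $f^{*}A$ and of $A$ agree. So $\varphi$ covers
an isomorphism $(B_{t},A_{t})\to(B_{t'},A_{t'})$. By Lemma~\ref{lem:van}(b) we have
$h^{0}\mo_{X}(E_{a})=1$, so $\varphi$ respects each divisor $E_{a}$. But each $D_{j}$ equals
$f(E_{a})$ for some $a$ independent of $t$. If $D_{j}$ is heavy, take the
corresponding vertex of $\Sigma$. If $D_{j}$ is light of level $n$, take the point
with entries $(2,1,\dots,1)$ at the $n-1$ divisors which cut out the stratum
\eqref{eq:Z}, and zero elsewhere. Thus the pairs are isomorphic. The converse
holds because $X_{t}$ and the generators of $\Pi_{0}$ are determined by the polarized
pair.
\end{proof}

\begin{corollary}\label{cor:mod}
For a complete family of admissible pairs, shrunk as above, the isomorphism
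classes of fibres are the points of a dense Zariski open subset $M^{\circ}$ of a
Calabi--Yau moduli space $M$ of dimension $h^{1}\Theta_{B}(\log D)$. If these classes
are the fibres of an open surjective morphism $S\to M'$ to a normal variety,
then $M'\cong M^{\circ}$.
\end{corollary}
\begin{proof}
By (a) the maps from $S$ to the Kuranishi spaces are submersions, so the
classifying morphism $S\to M$ is open. Its fibres are described by (b). The
resulting bijection $M'\to M^{\circ}$ is birational and is a homeomorphism, so it is
an isomorphism by normality.
\end{proof}

\begin{example}
A smooth hypersurface $D\subset\PP^{k}$ of degree $n(k+1)$, $n\geq2$, gives the
admissible pair $(\PP^{k},\frac1nD)$. Hence the moduli space of these hypersurfaces
is a dense open subset of a Calabi--Yau moduli space. For $k=1$ and $n\geq3$ it is
the moduli space of hyperelliptic curves of genus $n-1$.
\end{example}

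If $D$ contains an anticanonical divisor, the arithmetic conditions on the
weights can be dispensed with.

\begin{corollary}\label{cor:anti}
Let $B$ be a rationally connected projective manifold and let
$D=\sum D'_{j}+\sum D''_{i}$ have simple normal crossings. Suppose that
\[\sum D'_{j}\sim-K_{B},\qquad\sum a_{j}D'_{j}\sim\sum b_{i}D''_{i}\]
for some positive integers $a_{j},b_{i}$. Then $D$ is the support of the boundary
of an admissible pair. In particular the deformation space of $(B,D)$ is that of
a Calabi--Yau manifold.
\end{corollary}
\begin{proof}
Let $m$ be four times a common multiple of all $a_{j}$ and $b_{i}$. By
Lemma~\ref{lem:good}(c) there is a multiple $N$ of $m$ such that the numbers
$N/a_{j}$, $N/b_{i}$ and $N$ form a good set. Take
$\Delta=\sum(1-\frac{a_{j}}N)D'_{j}+\sum\frac{b_{i}}ND''_{i}$.
\end{proof}

\begin{example}\label{ex:toric}
Let $Q\subset\RR^{k}$ be any lattice polytope of dimension $k\geq1$. Let $B$ be a smooth
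projective toric variety whose fan refines the normal fan of $Q$, and let $D'$ be
its toric boundary. A non--degenerate Laurent polynomial with Newton polytope $Q$
defines a smooth divisor $D''$ such that $D=D'+D''$ has simple normal crossings.
Some multiple of $Q$ has an interior lattice point, so
Corollary~\ref{cor:anti} applies. As $\Theta_{B}(\log D')\cong\mo_{B}^{k}$, the sequence
\eqref{eq:log} shows that the family of all such polynomials is complete, and that
\[h^{1}\Theta_{X}=\#(Q\cap\ZZ^{k})-k-1 .\]
An automorphism of $B$ which preserves each component of $D'$ belongs to the
torus. Therefore the space of non--degenerate polynomials, divided by the
rescalings of the variables and of the polynomial, is a dense open subset of a
Calabi--Yau moduli space.

Batyrev's construction \cite{Bat} needs a reflexive polytope. Every lattice
polytope is a face of a reflexive one \cite{HM}, but this alone gives neither
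smoothness nor the right number of moduli.
\end{example}

The moduli spaces in the last two examples are unirational. We now use
Halphen surfaces to obtain the opposite behaviour.

\begin{theorem}\label{thm:gt}
For all $k\geq1$ and $m\geq4$ there is a Calabi--Yau moduli space $M$ of dimension $k$
with a dominant rational map to the $k$--th power of the modular curve $X_{1}(m)$.
In particular $M$ is of general type for $m\geq16$, and for $k=1$ its genus tends to
infinity with $m$.
\end{theorem}
\begin{proof}
The Hesse pencil defines a rational elliptic surface with four singular fibres
$F_{1},\dots,F_{4}$ of type $I_{3}$. Let $B$ be its logarithmic transform of order $m$
at a smooth fibre \cite[V.13]{BHPV}. It has one multiple fibre $mC$, with $C$
isogenous to the chosen fibre, and $K_{B}\sim-C$. As $\chi(\mo_{B})=1$ and all
plurigenera vanish, $B$ is a rational surface. Put $D=\sum F_{i}$, which consists of
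twelve $(-2)$--curves. Then $(B,\frac1{4m}D)$ is an admissible pair.

We claim that $h^{1}\Theta_{B}(\log D)=1$. We know that $h^{0}=0$, and \eqref{eq:log}
gives $\chi(\Theta_{B}(\log D))=-10+12=2$. By duality
$h^{2}=h^{0}(\Omega^{1}_{B}(\log D)\otimes K_{B})$. On a general fibre this bundle is an
extension of $\mo$ by $\mo$, which does not split because the fibration is not
isotrivial. So all its sections lie in $\mathcal F\otimes K_{B}$, where $\mathcal F$ is the
saturation of the pull--back of the logarithmic forms on the base with its four
marked points. We have $\mathcal F=\mo_{B}(2F_{1}+(m-1)C)$. Hence
$h^{2}=h^{0}\mo_{B}(2F_{1}+(m-2)C)=3$, and the claim follows.

Embed $B$ by a very ample line bundle without higher cohomology. The deformations
of $(B,D)$ are unobstructed, so an open subset $S_{0}$ of the Hilbert scheme of
surfaces with twelve curves carries a complete family containing it. All
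fibres of this family are of the same kind. Indeed, the relations $F_{i}\sim-mK$
persist and define a minimal elliptic fibration. By the canonical bundle formula
it has exactly one multiple fibre $mC_{t}$, and $C_{t}$ is smooth because the $F_{i}$
exhaust the Euler number. The curve $C_{t}$ is the only anticanonical divisor, and
its normal bundle has order exactly $m$ in $\Pic^{0}C_{t}$ (\cite[III.8.3]{BHPV}). This
defines a morphism $S_{0}\to X_{1}(m)$. Countably many families $S_{0}$ contain all
our surfaces, whereas $j(C)$ takes uncountably many values. So we can choose $S_{0}$
such that this morphism is dominant.

The family of $k$--fold products over $S=S_{0}^{k}$ is complete, with $h^{1}=k$ by the
K\"unneth formula. Corollary~\ref{cor:mod} gives a dominant map from an open subset
of $S$ to a Calabi--Yau moduli space $M$ of dimension $k$. For $k>1$ each factor is
isomorphic to a specified stratum of the boundary of the product. So the
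isomorphism class of the product pair determines that of each factor. Thus the
dominant map $S\to X_{1}(m)^{k}$ is constant on the fibres over $M$, and it factors
through a rational map from $M$. Finally, the genus of $X_{1}(m)$ is at least two
for $m\geq16$ and tends to infinity.
\end{proof}

\section{Non--arithmetic ball quotients}
\label{sec:ball}

Let $\mu_{1},\dots,\mu_{r}$ be rational numbers in $(0,1)$ with sum $2$, where $r\geq4$.
For distinct $t_{1},\dots,t_{r}\in\CC$ put
\[\eta_{t}=\prod_{j}(z-t_{j})^{-\mu_{j}}dz .\]
We shall use the following results of Deligne and Mostow
\cite[\S\S2, 3, 10--12]{DM}. The function $-\log\int_{\PP^{1}}|\eta_{t}|^{2}$ is the
potential of a complex hyperbolic metric on the moduli space $M_{0,r}$ of $r$ ordered
points on a line. Suppose that
\begin{equation}\label{eq:int}
(1-\mu_{i}-\mu_{j})^{-1}\in\ZZ\quad\text{whenever }i\neq j\text{ and }\mu_{i}+\mu_{j}<1 .
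\end{equation}
Then $M_{0,r}$ with this metric is a dense Zariski open subset of a quotient
$\BB^{r-3}/\Gamma_{\mu}$ of the ball by a lattice. The lattice is cocompact if and only if no
partial sum of the $\mu_{j}$ equals $1$. If $e$ is the least common denominator of the
$\mu_{j}$, it is arithmetic if and only if the fractional parts of $s\mu_{1},\dots,s\mu_{r}$
add up to $1$ or to $r-1$ for every unit $s\neq\pm1$ modulo $e$.

The weights we are interested in do not give admissible pairs on $\PP^{1}$. We
shall find admissible \emph{surfaces} with the same volume integral. Fix an even
number $n\geq4$ and disjoint sets of indices $J^{-}$, $J^{+}$, whose union $J$ has
$2k>0$ elements. Assume that
\begin{equation}\label{eq:mu}
\mu_{j}=\tfrac12\pm\tfrac1n\quad(j\in J^{\pm}),\qquad
\mu_{j}\in\left\{\tfrac1{m_{j}},1-\tfrac1{m_{j}}\right\}\quad(j\notin J),
\end{equation}
and that $n$, $\frac n2$ and the $m_{j}$ lie in a good set.

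Let $p(z)=\prod_{j\in J}(z-t_{j})$. Consider the smooth curve $C=\{w^{2}=p(z)\}$ of genus
$k-1$ in the total space of $\mo_{\PP^{1}}(k)$. We compactify this space to a
Hirzebruch surface by a section $C_{\infty}$ with $C_{\infty}^{2}=-k$, and put
\[\omega_{t}=\prod_{j\notin J}(z-t_{j})^{-\mu_{j}}\prod_{j\in J^{+}}(z-t_{j})^{-2/n}\,
\bigl(w^{2}-p(z)\bigr)^{-1+1/n}dz\wedge dw .\]
The substitution $w=\zeta\sqrt{p(z)}$ gives
\begin{equation}\label{eq:sep}
\omega_{t}=\eta_{t}\wedge(\zeta^{2}-1)^{-1+1/n}d\zeta .
\end{equation}
In particular $\omega_{t}$ has neither a zero nor a pole along $z=\infty$. Its poles
have order $1-\frac1n$ along $C$, order $\frac2n$ along $C_{\infty}$ and along the fibres
$F_{j}=\{z=t_{j}\}$ with $j\in J^{+}$, and order $\mu_{j}$ along the $F_{j}$ with $j\notin J$.

The polar divisor fails to have normal crossings only where $C$ is tangent to
$F_{j}$, $j\in J^{+}$. We blow up each such point, and then the common point of $C$,
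$F_{j}$ and the exceptional curve. The orders of the pole along the two new curves are
\[\left(1-\tfrac1n\right)+\tfrac2n-1=\tfrac1n\qquad\text{and}\qquad
\left(1-\tfrac1n\right)+\tfrac2n+\tfrac1n-1=\tfrac2n .\]
So we obtain a family of admissible pairs $(B_{t},\Delta_{t})$ over the space
$S\subset\CC^{r}$ of distinct points. We polarize it by a fixed combination of a
fibre, $C_{\infty}$ and the exceptional curves.

\begin{prop}\label{prop:ball}
Under the assumptions \eqref{eq:mu}, the quotient $M_{0,r}/\Sym(J^{-})$ is a dense
Zariski open subset of a Calabi--Yau moduli space. The Weil--Petersson metric on it
is the complex hyperbolic metric defined by $\mu$.
\end{prop}
\begin{proof}
By \eqref{eq:sep} the integral of $|\omega_{t}|^{2}$ is a constant multiple of the
integral of $|\eta_{t}|^{2}$. By Theorem~\ref{thm:fam}(c) the Weil--Petersson form on $S$
is then the pull--back of the complex hyperbolic form on $M_{0,r}$. It vanishes on
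the kernel of the Kodaira--Spencer map, so this map has rank at least $r-3$
everywhere.

We show that $h^{1}\Theta_{B}(\log D)=r-3$. We have $h^{0}=0$. On a general fibre of the
ruling, $\Omega^{1}_{B}(\log D)\otimes K_{B}$ is an extension of $\mo(-1)$ by $\mo(-2)$, so
$h^{2}=0$ by duality. Let $l=\#J^{+}$. Then $K_{B}^{2}=8-2l$ and
$\chi(\Theta_{B})=2K_{B}^{2}-10=6-4l$. The Euler characteristics of the normal bundles
of the components of $D$ are
\begin{itemize}
\item $1-k$ for $C_{\infty}$,
\item $3k-2l+2$ for $C$, which has self--intersection $4k-2l$,
\item $1$ for each of the $r-2k$ fibres with $j\notin J$,
\item $-1,-1,0$ for the three components of each of the $l$ blown--up fibres.
\end{itemize}
Their sum is $r+3-4l$, so $\chi(\Theta_{B}(\log D))=3-r$ by \eqref{eq:log}. Hence the
family is complete.

The class of a fibre is a rational combination of components of $D$, so an
isomorphism of two of our pairs respects the rulings. It induces a projective
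transformation of the line which respects each $t_{j}$ with $j\notin J^{-}$ and the set
of branch points of $C$. Conversely, every such transformation lifts to an
isomorphism of pairs. Now apply Corollary~\ref{cor:mod} with
$M'=M_{0,r}/\Sym(J^{-})$, noting that $\Pic S=0$.
\end{proof}

Suppose that \eqref{eq:int} holds as well. The permutations of $J^{-}$ are isometries of
$M_{0,r}$, so they lift to isometries of the ball which normalize $\Gamma_{\mu}$. Together
with $\Gamma_{\mu}$ these generate a lattice $\Gamma$ which contains $\Gamma_{\mu}$ with finite index.
Removing a proper subvariety does not change the metric completion. So the
Weil--Petersson completion of our moduli space is $\BB^{r-3}/\Gamma$.

\begin{theorem}\label{thm:ball}
There are Calabi--Yau moduli spaces of dimensions $1$, $2$ and $3$ whose
Weil--Petersson completions are quotients of the ball by non--arithmetic lattices.
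They include the quotients by
\begin{itemize}
\item[(a)] the Hecke triangle group $(2,n,\infty)$, for every even $n\geq8$,
\item[(b)] the non--cocompact lattice $\Gamma_{\mu}\subset\mathrm{PU}(2,1)$ with
$\mu=\frac1{12}(4,4,4,5,7)$,
\item[(c)] a cocompact lattice in $\mathrm{PU}(2,1)$ which contains $\Gamma_{\mu}$ with finite
index, where $\mu=\frac1{12}(4,4,5,5,6)$,
\item[(d)] the lattice $\Gamma_{\mu}\subset\mathrm{PU}(3,1)$ with $\mu=\frac1{12}(3,3,3,3,5,7)$.
\end{itemize}
\end{theorem}
\begin{proof}
For (a) take $\mu=(\frac12-\frac1n,\frac12-\frac1n,\frac12+\frac1n,\frac12+\frac1n)$, with all four
indices in $J$. The set $\{\frac n2,n\}$ is good, and \eqref{eq:int} holds because
$1-\mu_{1}-\mu_{2}=\frac2n$. The group $\Gamma_{\mu}$ is the triangle group
$(\frac n2,\infty,\infty)$. The transposition of $J^{-}$ fixes the elliptic point and
exchanges the cusps, so $\Gamma=(2,n,\infty)$. This group is arithmetic only for
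$n=3,4,6$, see \cite{Tak}.

In the other cases take $n=12$, and let $J^{-}$ and $J^{+}$ consist of the indices with
weights $\frac5{12}$ and $\frac7{12}$ respectively. Each time $J$ has two elements. The sets of
levels are
\[\{3,6,12\},\qquad\{2,3,6,12\},\qquad\{4,6,12\},\]
and they are good by Lemma~\ref{lem:good}(a) and (b). All positive numbers
$12(1-\mu_{i}-\mu_{j})$ divide $12$, so \eqref{eq:int} holds. In (b) and (d) the set $J^{-}$
has one element, so $\Gamma=\Gamma_{\mu}$. A partial sum of the weights equals $1$ in (b) and
(d), but not in (c). For $s=5$ the fractional parts add up to $3$, $2$ and $2$
respectively, while $r-1$ equals $4$, $4$ and $5$. So none of the three lattices is
arithmetic.
\end{proof}

\begin{remark}
In case (d) the manifolds $X$ have dimension $52$ and $h^{1}\Theta_{X}=3$. We have not
tried to make the dimension small. We do not know whether Theorem~\ref{thm:main}
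holds for arbitrary rational weights, nor whether all the lattices of Deligne and
Mostow uniformize Calabi--Yau moduli spaces.
\end{remark}

\end{document}
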